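\documentclass[12pt]{article}
\usepackage{fullpage,latexsym,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\pfend}{{\large $\Box$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\op}[1]{\mathcal{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Breather Modes of Time-Periodic Potentials Are Exceptional:\\
Ionization for Almost Every Depth, Amplitude and Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider linear Schr\"odinger equations in which a potential well is
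forced periodically in time, at arbitrary strength. Such equations can
have exact bound states, or breather modes, but these have long been
expected to be exceptional. We prove this in every dimension, for
exponentially decaying wells and for forcings of arbitrary continuous
waveform whose profile is bounded by a multiple of the well. For almost
every depth, amplitude and frequency there is no breather mode, and
every solution is asymptotically free. No Fermi golden rule, symmetry
or spectral condition is assumed. Breather modes are excluded in the
same way for the Coulomb well with compactly supported forcing. The
results follow from a dichotomy: if breather modes exist on a set of
parameters of positive measure, then they can be continued to the
adiabatic limit, and the forcing must leave an energy level exactly
fixed at every amplitude. We give an application to periodically
modulated optical waveguides.
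\end{abstract}

\noindent{\bf AMS Classification Scheme: 35Q41, 35P25, 81Q10, 81Q15, 78A50}

\section{Introduction and Overview}
Our subject is the long time behavior of solutions of
\begin{equation}
i\partial_tf=\big(-\Delta+V(x,\omega t)\big)f\equiv\op{H}(\omega t)f,
\qquad x\in\R^d,
\label{eq:schrod}
\end{equation}
where $V(x,\theta)$ is real, localized in $x$ and $2\pi$-periodic in
$\theta$. The flow is unitary in $L^2(\R^d)$. A {\em breather mode}, or
Floquet bound state, is a nonzero $L^2$ solution that returns to a
multiple of itself after one period. The system is {\em completely
ionized} if every solution leaves every bounded region. A typical
potential is a well of depth $a$, forced with amplitude $g$, waveform
$\eta$ and profile $w$:
\begin{equation}
V(x,\omega t)=-aU(x)+g\,\eta(\omega t)\,w(x).
\label{eq:model}
\end{equation}
The basic question is this: {\em can a bound state survive the forcing
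other than by an accident of the parameters?}

For weak forcing there is a detailed conditional theory
\cite{Y82,SW,KW}: a bound state decays provided that a Fermi golden
rule coefficient is nonzero. Strong forcing can behave differently.
The separable potentials of Miller and Akhmediev \cite{MA} are
genuinely time-dependent and have exact breather modes. Miller, Soffer
and Weinstein \cite{MSW} studied the decay of these modes under small
perturbations, again subject to a golden rule condition. They stated
the belief that breather modes of time-periodic potentials are highly
non-generic. Costin, Lebowitz, Stucchio and Tanveer \cite{CLST}
likewise expect ionization for essentially all wells and forcings.

At arbitrary strength, ionization has been proved one model at a time.
The models include point interactions \cite{CCLR,CDFM}, a delta well
in a dipole field \cite{CLS}, a sinusoidally modulated characteristic
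function \cite{CCL}, and the Coulomb well with sinusoidal radial
forcing that is strictly positive on a closed ball and zero outside it
\cite{CLT}. These results hold at all parameter values, and their
proofs depend on the special form of the model. No such statement can
hold in general. Besides the separable potentials, there are
three-parameter families of point interactions that have breather
modes on continuous sets of parameters \cite{CCLR,RCL}. For general
compactly supported potentials, it was observed in \cite{CCL} that a
breather mode solves a formally overdetermined system, which points to
generic ionization. The general decay theory of \cite{GJY} applies on
the orthogonal complement of the breather modes and does not decide
whether there are any.

In this paper we prove the expected statement within the natural
finite-dimensional families. Let $U\ge0$ be any bounded, exponentially
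decaying well, $w$ any nonzero profile with $|w|\le CU$, and $\eta$ any
nonconstant continuous waveform. Then {\em the potential
(\ref{eq:model}) has no breather mode, and is completely ionized, for
almost every $(a,g,\omega)$.} Arbitrary further terms may be added to
the forcing, each with its own amplitude.

Generic absence of embedded eigenvalues is usually proved by choosing,
from an infinite-dimensional space, a perturbation whose golden rule
coefficient is nonzero \cite{AHS}. With only a few parameters, and an
unknown mode, we have no such choice. Our argument is global instead.
We show that modes which exist on a set of parameters of positive
measure can be continued to all nearby parameters. They could be lost
only at one threshold of the continuous spectrum, and by adjusting the
depth we hold them at a fixed distance from it. We can then carry them
to the limit $\omega\to0$. There a mode cannot have any appreciable
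component above a certain energy $\lambda$, since that component would
radiate. On the other hand, the Feynman--Hellmann formula forces its
mean energy to equal $\lambda$. Its energy is therefore constant
throughout the period, and this is impossible for (\ref{eq:model}).

The strategy of continuing a hypothetical eigenvalue into a regime
where it cannot exist goes back to Thomas \cite{Thomas}, for spatially
periodic potentials. The rapid decay of the open channel components of
a mode is the counterpart of the compact support property in
\cite{CCL,CLT}.

In \S\ref{sec:setup} we state the results and introduce the coupled
mode equations. The continuation argument occupies
\S\ref{sec:analysis}, and the adiabatic limit is taken in
\S\ref{sec:adiabatic}. We treat the Coulomb well in
\S\ref{sec:coulomb}. In \S\ref{sec:application} we turn to waveguides
and to the separable potentials. Appendix~\ref{app:sources} contains
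the estimates for the free equation, and Appendix~\ref{app:scattering}
derives scattering from the absence of breather modes.

\medskip\noindent{\bf Regarding notation:} The circle
$\T=\R/2\pi\mathbb{Z}$ has total measure one. We write $\|\cdot\|$ and
$\la\cdot,\cdot\ra$ for the norm and inner product, antilinear on the
left, of both $L^2(\R^d)$ and $L^2(\T\times\R^d)$. The space $Y_\gamma$
has norm $\|f\|_\gamma\doteq\|e^{\gamma|x|}f\|$, and
$\la x\ra\doteq(1+|x|^2)^{1/2}$. A star denotes complex conjugation,
and ``null'' means of Lebesgue measure zero.

\section{Periodically Forced Wells}
\label{sec:setup}
\subsection{Hypotheses and results.}
Let $d\ge1$ and $m\ge1$. We make two assumptions.
\begin{itemize}
\item[\bf (H1)] $U$ is measurable, is not almost everywhere zero, and
satisfies $0\le U\le Ce^{-2\alpha|x|}$ for some $\alpha>0$. We denote
by $X$ the Banach space of real functions $v$ with $|v|\le cU$, the
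least such $c$ being the norm $\|v\|_X$.
\item[\bf (H2)] $V_{\rm s}\in X$, and $W_1,\dots,W_m$ are continuous
maps from $\T$ to $X$.
\end{itemize}
For $a\in\R$ and $g\in\R^m$ set
\begin{equation}
V_{a,g}(\theta)\doteq V_{\rm s}-aU+g\cdot W(\theta),\qquad
\op{H}_{a,g}(\theta)\doteq-\Delta+V_{a,g}(\theta).
\end{equation}
The {\em exceptional set} $\op{E}$ consists of those
$(a,g,\omega)\in\R\times\R^m\times(0,\infty)$ for which
(\ref{eq:schrod}), with $V=V_{a,g}$, has a breather mode.

\begin{theorem}
\label{thm:main}
Assume {\bf (H1)} and {\bf (H2)}, and let $W_1(\theta)=\eta(\theta)w$
with $\eta$ nonconstant and $0\ne w\in X$. Then $\op{E}$ is null and of
first category. For $(a,g,\omega)\notin\op{E}$ and every $L^2$ solution
$f$ there are $f_\pm\in L^2(\R^d)$ such that
\begin{equation}
\lim_{t\to\pm\infty}\|f(t)-e^{it\Delta}f_\pm\|=0.
\label{eq:scatter}
\end{equation}
In particular the system is completely ionized.
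\end{theorem}

This is a consequence of the following dichotomy, in which nothing is
assumed about the form of the forcing.

\begin{theorem}
\label{thm:dichotomy}
Assume {\bf (H1)} and {\bf (H2)}. Either $\op{E}$ is null, or there
are a number $\lambda<0$ and a Lipschitz function $a_\star:\R^m\to\R$
such that $\lambda$ is an eigenvalue of $\op{H}_{a_\star(g),g}(\theta)$
for every $g\in\R^m$ and every $\theta\in\T$.
\end{theorem}

\noindent{\bf Remark:} Every nonstationary real potential with
$e^{2\alpha|x|}V\in C(\T;L^\infty)$ belongs to a family covered by
Theorem~\ref{thm:main}. Take $U=e^{-2\alpha|x|}$, let $W_1$ be one
nonzero term $w\cos n\theta$ or $w\sin n\theta$, $n\ge1$, of the
Fourier series of $V$, and let $W_2=V-W_1$. Applied to a separable
potential, this also shows that $\op{E}$ can contain points with
$g_1\ne0$. \pfend

\subsection{Coupled mode equations.}
A breather mode has the form $f=e^{-i\lambda t}\psi(\omega t)$, where
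$\lambda$ is real and defined modulo $\omega$, and
$\psi(\theta)=\sum_n\psi_ne^{-in\theta}$. Its Fourier coefficients lie
in $H^2$ and satisfy
\begin{equation}
(-\Delta-E_n)\psi_n=-F_n,\qquad E_n\doteq\lambda+n\omega,\qquad
F\doteq V_{a,g}\psi.
\label{eq:cme}
\end{equation}
Conversely, let $\psi\in L^2(\T\times\R^d)$ be a nonzero solution of
(\ref{eq:cme}). Then $e^{-it\Delta}f$ has its time derivative in
$L^2_{\rm loc}(\R;L^2)$, so $f$ is a breather mode. By unitarity,
\begin{equation}
\|\psi(\theta)\|=\|\psi\|\quad\mbox{for all }\theta.
\label{eq:unitary}
\end{equation}

The propagator $\op{M}$ over one period and its adjoint are strongly
continuous in $(a,g,\omega)$, by the Dyson series. Let $\{u_k\}$ be an
orthonormal basis of $L^2$. By weak compactness, the parameters for
which $\op{M}$ has an eigenvector $u$ with $\|u\|\le1$ and
$|\la u_k,u\ra|\ge1/j$ form a closed set. Thus $\op{E}$ is a countable
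union of closed sets, and it is of first category whenever it is null.
The subset $\op{E}_1$ on which $\op{M}$ has the eigenvalue $1$ is a
countable union of closed sets for the same reason.

\subsection{Nonradiating sources.}
If $f\in Y_\beta$ with $\beta>0$, its Fourier transform is holomorphic
in the tube $|\im\zeta|<\beta$. For a spherical harmonic $S$ of degree
$l$ define the moment
\begin{equation}
\mu_S(E,f)\doteq k^{-l}\int_{|\sigma|=1}S(\sigma)\hat f(k\sigma)\,
d\sigma,\qquad k^2=E.
\end{equation}
When $d=1$ the harmonics are $1$ and $\sigma$. Only the Taylor terms of
$\hat f$ of degrees $l,l+2,\dots$ contribute. Hence $\mu_S(E,\cdot)$ is
a bounded functional on $Y_\beta$, holomorphic in the region
$|\im\sqrt E|<\beta$. This region contains $(-\beta^2,\infty)$. For $E$
in that interval we call $f$ {\em nonradiating at $E$} if all its
moments vanish. The next three propositions are proved in
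Appendix~\ref{app:sources}.

\begin{prop}
\label{prop:division}
Let $f\in Y_\beta$ and $E>-\beta^2$.
\begin{itemize}
\item[(a)] If $f$ is nonradiating at $E$, then $(-\Delta-E)u=f$ has a
unique solution $u\in H^2$. For $0\le\gamma<\beta$, and with $C$
independent of $E$,
\[
\la E\ra^{1/2}\|u\|_\gamma+\|\nabla u\|_\gamma\le C\|f\|_\beta.
\]
\item[(b)] If the equation has a solution in $Y_\gamma$, where
$\gamma\ge0$ and $E>-\gamma^2$, then $f$ is nonradiating at $E$.
\end{itemize}
\end{prop}

\begin{prop}
\label{prop:leftinverse}
Every point of $(-\alpha^2,\infty)$ has a complex neighborhood on which
there is a holomorphic family of bounded operators
$\op{G}(E):Y_\alpha\to H^2$ with the following property. If $E$ is real
and $f$ is nonradiating at $E$, then $\op{G}(E)f$ is the solution $u$
above.
\end{prop}

\begin{prop}
\label{prop:frozen}
Let $K\subset X$ be compact and $E_{\min}>-\alpha^2$. There is a
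constant $C$ such that
\[
\|u\|\le C\|(-\Delta+v-E)u\|_\alpha
\]
whenever $v\in K$, $E\ge E_{\min}$ and $u,\Delta u\in Y_\alpha$.
\end{prop}

We also use the limiting absorption principle \cite{Agmon} for
$\op{R}(E)=(-\Delta-E)^{-1}$. The compact operators
$\la x\ra^{-1}\op{R}(E)\la x\ra^{-1}$ extend continuously in norm to
$\im E\ge0$, $E\ne0$, and have norm $O(|E|^{-1/2})$ for large $|E|$.
For $E>0$ we let $\op{R}(E)$ denote the boundary value from above. Then
$\im\la f,\op{R}(E)f\ra$ is a positive multiple of the integral of
$|\hat f|^2$ over the sphere $|\xi|^2=E$. If $f$ is nonradiating at
$E>0$ then $\op{R}(E)f=u$, because
$\op{R}(E+i\epsilon)f=u+i\epsilon\op{R}(E+i\epsilon)u\to u$ in $L^2$.

\section{Continuation of Breather Modes}
\label{sec:analysis}
From now on we regard $q=(\lambda,g,\omega)$ as the parameter and the
depth $a$ as the eigenvalue. The parameter ranges over the open convex
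set
\begin{equation}
\Pi\doteq\{(\lambda,g,\omega):\ \lambda<0,\ \omega>0,\
\lambda+\omega>-\alpha^2\}.
\end{equation}
On $\Pi$ we have $E_n<0$ for $n\le0$, and $E_n>-\alpha^2$ for $n\ge1$.

\subsection{Tight modes.}
The channels $n\ge1$ will be open at the start of the continuation, and
some of them will close as $\omega$ decreases. The following definition
keeps track of the fact that they do not radiate.

\begin{definition}
A {\em tight mode} at $(q,a)\in\Pi\times\C$ is a nonzero solution
$\psi\in L^2(\T\times\R^d)$ of (\ref{eq:cme}) with $\psi_n\in Y_\alpha$
for all $n\ge1$. The set of $(q,a)$ at which a tight mode exists is
denoted by $Z$.
\end{definition}

Since $\|F\|_{2\alpha}\le C\|\psi\|$, Proposition~\ref{prop:division}
shows that an $L^2$ solution is tight exactly when $F_n$ is
nonradiating at $E_n$ for every $n\ge1$. In that case
\begin{equation}
\|\psi_n\|_\alpha+\|\nabla\psi_n\|_\alpha\le C\|F_n\|_{2\alpha},\qquad
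\la E_n\ra^{1/2}\|\psi_n\|\le C\|F_n\|_\alpha\qquad(n\ge1).
\label{eq:apriori}
\end{equation}
For $n\le0$ we have $\psi_n=-\op{R}(E_n)F_n$. Consequently, locally
uniformly in $q$,
\begin{equation}
\la n\ra\|\psi_n\|^2\le C\|F_n\|_\alpha^2\qquad(n\in\mathbb{Z}).
\label{eq:tails}
\end{equation}
We call $(\sum_n\la n\ra\|\psi_n\|^2)^{1/2}$ the {\em strong norm}, and
set $(\op{N}\psi)_n=n\psi_n$.

Let $\psi$ and $\psi'$ be tight modes at $(q,a)$ and $(q',a')$. By
(\ref{eq:cme}),
$\la\psi_n,F_n'\ra-\la F_n,\psi_n'\ra=(E_n'-E_n)\la\psi_n,\psi_n'\ra$.
Summing over $n$ gives
\begin{equation}
(a'-a^*)\la\psi,U\psi'\ra=(g'-g)\cdot\la\psi,W\psi'\ra
-(\lambda'-\lambda)\la\psi,\psi'\ra
-(\omega'-\omega)\la\psi,\op{N}\psi'\ra.
\label{eq:identity}
\end{equation}
When $\omega'=\omega$ this holds for any two $L^2$ solutions. We always
have $\la\psi,U\psi\ra>0$, since otherwise $F=0$ and hence $\psi=0$.
Taking $\psi'=\psi$, we see that {\em $a$ is real at every point of
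$Z$.}

\begin{lemma}
\label{lem:compact}
Let $\psi^k$ be normalized tight modes at
$(q_k,a_k)\to(q,a)\in\Pi\times\R$. Then a subsequence converges in the
strong norm to a tight mode at $(q,a)$. In particular $Z$ is closed in
$\Pi\times\R$.
\end{lemma}
\pf For each $n$ the sequence $\psi_n^k$ is precompact in $L^2$. For
$n\ge1$ this follows from (\ref{eq:apriori}), and for $n\le0$ from the
compactness of $\op{R}(E_n):Y_\alpha\to L^2$. By (\ref{eq:tails}) the
strong norms are bounded, so a subsequence converges in
$L^2(\T\times\R^d)$. Then $F^k$ converges in $\ell^2(Y_\alpha)$, and its
tails are uniformly small. A second use of (\ref{eq:tails}) gives
convergence in the strong norm. The limit is tight by
(\ref{eq:apriori}) and Fatou's lemma. \pfend

\begin{lemma}
\label{lem:slope}
Let $q(s)$ move in $\Pi$ with constant velocity
$(\dot\lambda,\dot g,\dot\omega)$, and let $a(s)$ be continuous with
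$(q(s),a(s))\in Z$. Then each Dini derivative of $a$ at $s$ equals
\begin{equation}
\frac{\dot g\cdot\la\psi,W\psi\ra-\dot\lambda
-\dot\omega\la\psi,\op{N}\psi\ra}{\la\psi,U\psi\ra}
\label{eq:slope}
\end{equation}
for some normalized tight mode $\psi$ at $(q(s),a(s))$.
\end{lemma}
\pf Choose $s_k\to s$ along which the difference quotients tend to the
Dini derivative. By Lemma~\ref{lem:compact} we may assume that
normalized tight modes $\psi^k$ at $s_k$ converge to some $\psi$. Apply
(\ref{eq:identity}) with $\psi'=\psi^k$ and divide by $s_k-s$. \pfend

\subsection{Persistent modes.}
Let $\pi(q,a)=q$. We call a point of $Z$ {\em persistent} if
$\pi(Z\cap O)$ fails to be null for every neighborhood $O$ of that
point. The persistent points form a closed subset $Z_\star$ of $Z$.

\begin{lemma}
\label{lem:null}
If $Z_\star$ is empty, then $\op{E}$ is null.
\end{lemma}
\pf Fix $(g,\omega)$ and take $\lambda=0$. By (\ref{eq:identity}), the
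nonzero functions $U^{1/2}\psi$ belonging to different depths are
orthogonal, so only countably many depths occur. Hence $\op{E}_1$ is
null by Fubini's theorem.

At a point of $\op{E}\setminus\op{E}_1$ we can choose
$\lambda\in(-\omega,0)$. Then $E_n>0$ for $n\ge1$, and the mode is tight
by Proposition~\ref{prop:division}(b) with $\gamma=0$. Consider the
separable metric space of triples $(q,a,\psi)$, where $\psi$ is a
normalized tight mode at $(q,a)$, with the strong norm used for $\psi$.
By (\ref{eq:identity}), each triple has a neighborhood on which $a$ is
a Lipschitz function of $q$. Since $Z_\star$ is empty, the neighborhood
can be chosen so that $q$ ranges over a null subset of $\R^{m+2}$. The
corresponding points $(a,g,\omega)\in\R^{m+2}$ form a Lipschitz image
of this set, and so a null set. Countably many such neighborhoods cover
the space. \pfend

The main step is that persistence on a set of positive measure implies
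persistence on an open set.

\begin{prop}
\label{prop:open}
Let $(q^0,a^0)\in Z_\star$. There is a continuous function $a(q)$,
defined near $q^0$, such that $a(q^0)=a^0$ and $(q,a(q))\in Z_\star$.
\end{prop}
\pf We first describe $Z$ by holomorphic equations. A change in
$\omega$ moves $E_n$ by an amount that is unbounded in $n$, so we
complexify on one side only. For small $\delta$ let
\[
\Omega\doteq\{q\in\C^{m+2}:\ |\re q_j-q_j^0|\le\delta,\
0\le\im q_j\le\delta\ \mbox{ for all }j\},\qquad
I\doteq\Omega\cap\R^{m+2}.
\]
Choose $n_1$ so that $\re E_n\ge1$ on $\Omega$ for $n\ge n_1$. For
these $n$ we also have $\im E_n\ge0$. Put
\[
\op{G}_n(q)=\op{R}(E_n)\quad(n\le0\mbox{ or }n\ge n_1),\qquad
\op{G}_n(q)=\op{G}(E_n)\quad(1\le n<n_1),
\]
using Proposition~\ref{prop:leftinverse} for the finitely many
intermediate channels. These operators are compact from $Y_\alpha$ to
$\la x\ra L^2$, and their norms tend to zero uniformly as
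$|n|\to\infty$. Therefore
\[
\op{T}(q,a)\doteq1+V_{a,g}\bigoplus_n\op{G}_n(q)
\]
is a compact perturbation of the identity on
$\ell^2(Y_\alpha)=L^2(\T;Y_\alpha)$. It is norm continuous on
$\Omega\times\C$ and holomorphic in the interior. For $q\in I$, the
relations $F=V_{a,g}\psi$ and $\psi_n=-\op{G}_nF_n$ identify the tight
modes with the nonzero solutions of
\begin{equation}
\op{T}(q,a)F=0,\qquad\mu_S(E_n,F_n)=0\quad\mbox{for all $n\ge1$ and all }S.
\label{eq:system}
\end{equation}
Indeed, a tight mode gives such a solution. Conversely, given
(\ref{eq:system}), Proposition~\ref{prop:division}(a) shows that $\psi$
is square integrable and solves (\ref{eq:cme}). It is tight because the
moments vanish.

Choose a finite rank operator $\op{J}F=\sum_{i=1}^r\la x_i,F\ra y_i$,
with the $y_i$ independent, such that $\op{T}+\op{J}$ is invertible at
$(q^0,a^0)$. After decreasing $\delta$ it is invertible for
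$q\in\Omega$ and $a$ near $a^0$. For $c\in\C^r$ let
$F(c)=(\op{T}+\op{J})^{-1}\sum_ic_iy_i$. The kernel of $\op{T}$ consists
of those $F(c)$ for which $c_i=\la x_i,F(c)\ra$ for all $i$. Thus
(\ref{eq:system}) becomes a countable linear system for $c$. It has a
nonzero solution exactly when all its $r\times r$ minors vanish.

Let $\op{D}$ be the vector space spanned by these minors. Each
$D\in\op{D}$ involves finitely many moments. It is therefore
continuous, and holomorphic in the interior, on a set obtained by
reducing the imaginary height of $\Omega$. The height depends on $D$,
{\em but the real face $I$ does not.}

There are no tight modes with nonreal $a$, so some minor $D_0$
satisfies $D_0(q^0,\cdot)\not\equiv0$. Choose $\epsilon$ so small that
$a^0$ is its only zero in $|a-a^0|\le\epsilon$. Decrease $\delta$ so
that $D_0\ne0$ for $q\in\Omega$ and $|a-a^0|=\epsilon$. Then
$D_0(q,\cdot)$ has a fixed number of zeros $a_1(q),\dots,a_p(q)$ in the
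disc. For $D\in\op{D}$ form the resultant
\[
\rho_D(q)\doteq\prod_{i=1}^pD(q,a_i(q)).
\]
It is a polynomial in the power sums
$(2\pi i)^{-1}\oint D^j\,\partial_aD_0/D_0\,da$. So it too is continuous
up to $I$ and holomorphic in the interior.

By persistence, $\rho_D$ vanishes on a subset of $I$ of positive
measure. By the theorem of F. and M. Riesz, a function that is
holomorphic in a rectangle and continuous on its closure is zero if it
vanishes on a boundary set of positive length. We apply this in one
variable at a time, using Fubini's theorem, and conclude that
$\rho_D=0$ on $I$.

Fix $q\in I$. We have shown that $\op{D}$ is the union of the $p$
subspaces $\{D:D(q,a_i(q))=0\}$, so it equals one of them. Hence every
$q\in I$ has an $a$ with $|a-a^0|<\epsilon$ and $(q,a)\in Z$. If $q$ is
interior to $I$, one of these points is persistent. Otherwise, by
compactness of $[a^0-\epsilon,a^0+\epsilon]$, such an $a$ would exist
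only for a null set of parameters near $q$.

Let $a(q)$ be the least $a\in[a^0-\epsilon,a^0+\epsilon]$ with
$(q,a)\in Z_\star$. It is not an endpoint, and $a(q^0)=a^0$. It is lower
semicontinuous because $Z_\star$ is closed. It is upper semicontinuous
because the preceding argument applies at $(q,a(q))$ with arbitrarily
small $\epsilon$. \pfend

\subsection{Passage to low frequency.}
We have no bound for (\ref{eq:slope}) that would allow us to send
$\omega$ to zero directly. So we first turn the forcing off, then lower
the frequency, and then turn the forcing on again.

\begin{prop}
\label{prop:global}
Suppose that $Z_\star$ is not empty. There are $\lambda\in(-\alpha^2,0)$,
$\omega_0>0$ and $L>0$ with the following property. For every
$g\in\R^m$ and $0<\omega\le\omega_0$ there is an $a$ such that
\[
(\lambda,g,\omega,a)\in Z_\star,\qquad|a|\le L(1+|g|).
\]
\end{prop}
\pf Let $L_0=\max_\theta(\sum_j\|W_j(\theta)\|_X^2)^{1/2}$. By
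Lemma~\ref{lem:slope}, the functions in Proposition~\ref{prop:open} are
locally Lipschitz in $g$ with constant $L_0$. It follows that if
$(\lambda,g,\omega,a)\in Z_\star$, then for every $g'$ there is an $a'$
with
\begin{equation}
(\lambda,g',\omega,a')\in Z_\star,\qquad|a'-a|\le L_0|g'-g|.
\label{eq:moveg}
\end{equation}
Indeed, on the segment from $g$ to $g'$, the points with this property
form a closed set that contains a forward neighborhood of each of its
points. In particular $Z_\star$ contains a point
$(\lambda_0,0,\omega_0,a_0)$.

When $g=0$ the channels decouple. A tight mode then has $\psi_n=0$ for
$n\ge1$, by Proposition~\ref{prop:frozen}, so that
$\la\psi,\op{N}\psi\ra\le0$. Also, $-\Delta+V_{\rm s}-aU$ must have a
negative eigenvalue, so $a>-\|V_{\rm s}\|_X$.

Fix $\lambda\in[\lambda_0,0)$ with $\lambda>-\alpha^2$, and let
$\omega\le\omega_0$. On the segment from $(\lambda_0,0,\omega_0)$ to
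$(\lambda,0,\omega)$ the expression (\ref{eq:slope}) is nonpositive.
The same continuation argument yields $(\lambda,0,\omega,a)\in Z_\star$
with $-\|V_{\rm s}\|_X<a\le a_0$. A second use of (\ref{eq:moveg})
completes the proof. \pfend

\section{The Adiabatic Limit}
\label{sec:adiabatic}
\subsection{Tight modes at low frequency.}
The mean energy of a normalized tight mode is
\begin{equation}
\|\nabla\psi\|^2+\la\psi,V_{a,g}\psi\ra
=\lambda+\omega\la\psi,\op{N}\psi\ra.
\label{eq:energy}
\end{equation}
We show that as $\omega\to0$ this cannot exceed $\lambda$, and we
identify the case of equality. No gap condition is needed.

\begin{prop}
\label{prop:adiabatic}
Fix $\lambda\in(-\alpha^2,0)$. Let $\psi^k$ be normalized tight modes
at $(\lambda,g_k,\omega_k,a_k)$, where $\omega_k\to0$ and
$(a_k,g_k)\to(a,g)$. Then:
\begin{itemize}
\item[(a)] $\omega_k\sum_{n\ge1}n\|\psi_n^k\|^2\to0$.
\item[(b)] The potential $V_{a,g}$ is not everywhere nonnegative.
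\item[(c)] If $\liminf\omega_k\la\psi^k,\op{N}\psi^k\ra\ge0$, then
$\lambda$ is an eigenvalue of $\op{H}_{a,g}(\theta)$ for every $\theta$.
\end{itemize}
\end{prop}
\pf We drop the index $k$, and write $V$ and $\op{H}$ for
$V_{a_k,g_k}$ and $\op{H}_{a_k,g_k}$. For an integer $M\ge1$ introduce
the windowed sums
\[
\op{S}_l\phi(\theta)\doteq\sum_{n=l}^{l+M-1}\phi_ne^{-in\theta}
=\int_\T e^{il(\theta'-\theta)}
\Big(\sum_{j=0}^{M-1}e^{ij(\theta'-\theta)}\Big)\phi(\theta')\,d\theta'.
\]
Let $\Phi_M$ be the Fej\'er kernel. Parseval's identity in $l$ gives,
in any of our Hilbert norms,
\begin{equation}
\frac1M\sum_l\|\op{S}_l\phi(\theta)\|^2
=\int_\T\Phi_M(\theta'-\theta)\|\phi(\theta')\|^2\,d\theta'.
\label{eq:parseval}
\end{equation}
From (\ref{eq:cme}) we obtain
\begin{equation}
(\op{H}(\theta)-E_l)\op{S}_l\psi(\theta)=b_l(\theta)+c_l(\theta),
\label{eq:window}
\end{equation}
where
\[
b_l=\omega\sum_{n=l}^{l+M-1}(n-l)\psi_ne^{-in\theta},\qquad
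c_l=V\op{S}_l\psi-\op{S}_l(V\psi).
\]
Each index $n$ lies in $M$ windows. Using (\ref{eq:apriori}) for the
weighted norms, we get
\begin{equation}
\frac1M\sum_l\|b_l\|^2+\frac1M\sum_{l\ge1}\|b_l\|_\alpha^2
\le C\omega^2M^2.
\label{eq:b}
\end{equation}
Next apply (\ref{eq:parseval}) to
$\phi(\theta')=(V(\theta)-V(\theta'))\psi(\theta')$. By
(\ref{eq:unitary}) and the uniform continuity of $W$,
\begin{equation}
\frac1M\sum_l\|c_l\|_\alpha^2\le\epsilon_M,
\label{eq:c}
\end{equation}
where $\epsilon_M$ is independent of $k$ and tends to zero as
$M\to\infty$. Put $\kappa=\omega^2M^2+\epsilon_M$.

For $l\ge1$, the function $\op{S}_l\psi(\theta)$ and its Laplacian lie
in $Y_\alpha$, and $E_l\ge\lambda$. Proposition~\ref{prop:frozen}
therefore applies to (\ref{eq:window}) for each $\theta$, and gives
$M^{-1}\sum_{l\ge1}\|\op{S}_l\psi\|^2\le C\kappa$. Since
$\op{S}_lF=V\op{S}_l\psi-c_l$, it follows that
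\[
\sum_{n\ge M}\|F_n\|_\alpha^2\le\frac1M\sum_{l\ge1}
\|\op{S}_lF\|_\alpha^2\le C\kappa.
\]
As $n\omega\le C\la E_n\ra$, the second estimate in (\ref{eq:apriori})
now yields
\[
\omega\sum_{n\ge1}n\|\psi_n\|^2\le\omega M+C\kappa.
\]
Letting $k\to\infty$ and then $M\to\infty$ proves (a). By (a) and
(\ref{eq:energy}), $\limsup\la\psi,V\psi\ra\le\lambda<0$. This proves
(b).

Under the hypothesis of (c), part (a) implies that
\begin{equation}
\omega\sum_n|n|\,\|\psi_n\|^2\to0.
\label{eq:concentrate}
\end{equation}
Suppose that $\lambda$ is not an eigenvalue of
$\op{H}_{a,g}(\theta_0)$. Being negative, it is then outside the
spectrum. So there are an arc $J$ and a number $\delta>0$ such that,
for large $k$, the energy $E_l$ is at distance at least $\delta$ from
the spectrum of $\op{H}(\theta)$ whenever $\theta\in J$ and
$|l|\omega\le\delta$. For $\phi=\psi$, the right side of
(\ref{eq:parseval}) equals $1$ at every $\theta$, by
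(\ref{eq:unitary}). We integrate over $J$ and use
(\ref{eq:window})--(\ref{eq:c}) for the terms with
$|l|\omega\le\delta$. The result is
\[
|J|\le C\delta^{-2}\kappa+\sum_{|n|\omega>\delta-M\omega}\|\psi_n\|^2.
\]
By (\ref{eq:concentrate}), the right side tends to zero when
$k\to\infty$ and then $M\to\infty$. This contradiction proves (c).
\pfend

\subsection{Proof of Theorem~\ref{thm:dichotomy}.}
\label{sec:proof}
Suppose that $\op{E}$ is not null. By Lemma~\ref{lem:null} we may take
$\lambda$, $\omega_0$ and $L$ from Proposition~\ref{prop:global}.
Increase $L$ so that $V_{a,g}\ge0$ when $a=-L(1+|g|)$, and define
\[
A(g,\omega)\doteq\min\{a\ge-L(1+|g|):\ (\lambda,g,\omega,a)\in Z_\star\}.
\]
Then $|A|\le L(1+|g|)$. Let $g$ range over an open ball. By
Proposition~\ref{prop:adiabatic}(b), we have $A>-L(1+|g|)$ throughout
the ball once $\omega$ is small enough. For such $\omega$ the function
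$A$ is continuous: it is lower semicontinuous because $Z_\star$ is
closed, and upper semicontinuous by Proposition~\ref{prop:open}. By
Lemma~\ref{lem:slope} it is Lipschitz in $g$ with constant $L_0$. Hence
so is
\[
a_\star(g)\doteq\liminf_{\omega\downarrow0}A(g,\omega).
\]

Fix $g$, and suppose that $\lambda$ fails to be an eigenvalue of
$\op{H}_{a_\star(g),g}(\theta)$ for some $\theta$. By
Proposition~\ref{prop:adiabatic}(c) there is a $\delta>0$ such that
\[
\omega\la\psi,\op{N}\psi\ra\le-\delta
\]
for every normalized tight mode at $(\lambda,g,\omega,a)$ with
$\omega\le\delta$ and $|a-a_\star(g)|\le\delta$. Regard $A$ as a
function of $\tau=-\log\omega$. By Lemma~\ref{lem:slope}, for large
$\tau$ all its Dini derivatives are at most $-\delta/\|U\|_{L^\infty}$
as long as it lies in the band $|A-a_\star(g)|\le\delta$.

By the definition of $a_\star$, the function $A$ visits this band at
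arbitrarily large $\tau$. It must then leave through the lower edge,
and it can never rise above that edge again. Thus
$\liminf A\le a_\star(g)-\delta$, which is a contradiction. \pfend

\subsection{Proof of Theorem~\ref{thm:main}.}
It remains to show that a forcing of product form cannot leave an
energy level fixed. This needs an argument because $w$ may change sign.

\begin{lemma}
\label{lem:pencil}
Let $v,w\in X$ with $w\ne0$, and let $\op{H}=-\Delta+v$. No number
$\lambda<0$ is an eigenvalue of $\op{H}+sw$ for all $s$ in an interval.
\end{lemma}
\pf Suppose the contrary. The analytic Fredholm theorem, applied to
$1+(v+sw)\op{R}(\lambda)$, gives for every $s\in\C$ a nonzero
$\phi_s\in H^2$ with $(\op{H}-\lambda)\phi_s=-sw\phi_s$. If $s$ and $s'$
lie in the open upper half-plane, then
\[
\la\phi_{s'},(\op{H}-\lambda)\phi_s\ra=-s\la\phi_{s'},w\phi_s\ra
=-s'^*\la\phi_{s'},w\phi_s\ra,
\]
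so all three expressions vanish. The quadratic form of $\op{H}-\lambda$
is therefore zero on the span of these $\phi_s$. The spectral
projection of $\op{H}$ onto $(-\infty,\lambda]$ is then injective on
that span. Since the projection has finite rank, the span is
finite-dimensional.

Take a linear relation $\sum_{i=1}^rc_i\phi_{s_i}=0$ of minimal length,
with the $s_i$ distinct, and let
\[
\chi=\sum_ic_is_i\phi_{s_i}=\sum_{i\ge2}c_i(s_i-s_1)\phi_{s_i}.
\]
By minimality $\chi\ne0$. Applying $\op{H}-\lambda$ to the relation
gives $w\chi=0$. On the set where $w\ne0$ we thus have $\chi=0$, and so
$\Delta\chi=0$ almost everywhere on that set, because $\chi\in H^2$. On
the set where $w=0$ we have
$(\op{H}-\lambda)\chi=-w\sum_ic_is_i^2\phi_{s_i}=0$. Hence
$(\op{H}-\lambda)\chi=0$ on $\R^d$. But a solution of a Schr\"odinger
equation with locally bounded potential on a connected open set is zero
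if it vanishes on a set of positive measure \cite{FG}. This contradicts
$\chi\ne0$. \pfend

If $\op{E}$ were not null, Theorem~\ref{thm:dichotomy} with
$g=(1,0,\dots,0)$ would contradict Lemma~\ref{lem:pencil}, since the
range of $\eta$ is an interval. So $\op{E}$ is null, and hence of first
category. The limit (\ref{eq:scatter}) is
Proposition~\ref{prop:scatter}. This completes the proof of
Theorem~\ref{thm:main}. \pfend

\section{The Coulomb Well}
\label{sec:coulomb}
The method also applies in the setting of \cite{CLT}, without radial
symmetry, positivity of the profile, or sinusoidal time dependence.

\begin{theorem}
\label{thm:coulomb}
Let $d=3$, $U=1/|x|$ and $V_{\rm s}=0$. Let the
$W_j\in C(\T;L^\infty)$ be real and vanish outside a closed ball $B$
centered at the origin. Then the conclusion of
Theorem~\ref{thm:dichotomy} holds. If $W_1=\eta w$ with $\eta$
nonconstant and $w\ne0$, then $\op{E}$ is null and of first category.
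Outside $\op{E}$, the probability of any bounded region tends to zero
in time average, for every solution.
\end{theorem}

For $a>0$, a rescaling of space and time turns the potential into
$-1/|x|+a^{-2}g\cdot W(x/a,a^{-2}\omega t)$. For hydrogen itself, the
parameters are thus the width, amplitude and frequency of the forcing.

\medskip
\pf We replace the estimates that used exponential decay. Define $\Pi$
with $\alpha=1$, and now call a mode {\em tight} if $\psi_n$ is
supported in $B$ for all $n\ge1$. Separation of variables shows that
the Coulomb equation at positive energy has no nonzero $L^2$ solution
outside $B$. So any breather mode has $\psi_n$ supported in $B$
whenever $E_n>0$, as Lemma~\ref{lem:null} requires.

{\em A priori estimates.} Let the real quantities $a$ and
$v\in L^\infty$ be bounded, let $E\ge-1$, and let $u\in H^2$ be
supported in $B$. We claim that
\begin{equation}
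\la E\ra^{1/2}\|u\|+\|\nabla u\|\le C\|(-\Delta-aU+v-E)u\|.
\label{eq:coulomb}
\end{equation}
We have $\la u,Uu\ra\le2\|u\|\|\nabla u\|$ by Hardy's inequality, and
the virial identity
\[
\re\big\la(x\cdot\nabla+\tfrac32)u,(-\Delta-aU-E)u\big\ra
=\|\nabla u\|^2-\tfrac a2\la u,Uu\ra.
\]
These bound $\|\nabla u\|$ by the right side of (\ref{eq:coulomb}) plus
$C\|u\|$. Pairing the equation with $u$ gives the same bound for
$|E|^{1/2}\|u\|$. If the extra term could not be removed, compactness
would produce a nonzero solution of the homogeneous equation supported
in $B$. Unique continuation in $\R^3\setminus\{0\}$ forbids this.

Write the coupled mode equations as $(-\Delta-aU-E_n)\psi_n=-F_n$, now
with $F=g\cdot W\psi$. For tight modes, (\ref{eq:coulomb}) replaces both
(\ref{eq:apriori}) and Proposition~\ref{prop:frozen}. For $n\le0$ we
pair the equation with $\psi_n$. For all $n$ we obtain
\[
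\|\nabla\psi_n\|^2+|E_n|\,\|\psi_n\|^2\le C(\|\psi_n\|^2+\|F_n\|^2),
\]
which replaces (\ref{eq:tails}) and is also valid when $\lambda=0$.
Thus $\|\nabla\psi\|$ and $\la\psi,U\psi\ra$ are bounded for normalized
modes, uniformly in $\omega$, when $(a,g)$ is bounded. By Hardy's
inequality the form of $U$ is continuous along $L^2$ convergent
sequences of such modes. Since $\op{R}(E)U$ is compact for $E<0$, the
proofs of (\ref{eq:identity}) and of
Lemmas~\ref{lem:compact}--\ref{lem:null} go through.

{\em The Fredholm system.} In Proposition~\ref{prop:open} take
\[
\op{G}_n=\op{R}(E_n)\quad(n\le0),\qquad
\op{G}_n=(-\Delta-i1_{B^c}-E_n)^{-1}\quad(n\ge1).
\]
The second inverse exists for $\im E_n\ge0$. Indeed the operator equals
$-\Delta-(E_n+i)+i1_B$, so it is Fredholm of index zero. Taking
imaginary parts shows that an element of its kernel is supported in
$B$. It is then an $L^2$ eigenfunction of $-\Delta$, and so vanishes.

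For $\im z\ge1$ the kernel of $\op{R}(z)$ is bounded by
$(4\pi|x-y|)^{-1}$, so $\|U\op{R}(z)U\|\le4$ by Hardy's inequality.
Also $\op{R}\op{R}^\dagger=\im\op{R}/\im z$, and hence
$(1+U)\op{R}(z)(1+U)$ is uniformly bounded. Truncating $U^{1/2}$ to
$\epsilon\le|x|\le1/\epsilon$ changes it by at most
$\sqrt\epsilon\,(1+U)$. The limiting absorption principle therefore
shows that $U^{1/2}\op{R}(z)U^{1/2}$, and with it $\op{R}(z)U^{1/2}$,
tends to zero in norm as $\re z\to\infty$. The same is clear as
$\re z\to-\infty$. By the resolvent identity, the compact operators
$U^{1/2}\op{G}_nU^{1/2}$ and $\op{G}_nU^{1/2}$ tend to zero as
$|n|\to\infty$.

Tight modes now correspond, through $\psi_n=-\op{G}_nU^{1/2}h_n$, to
the nonzero $h\in\ell^2(L^2)$ with
\[
h+\frac{V_{a,g}}U\Big(\bigoplus_nU^{1/2}\op{G}_nU^{1/2}\Big)h=0,\qquad
1_{B^c}\,\op{G}_nU^{1/2}h_n=0\quad(n\ge1).
\]
This system has all the properties of (\ref{eq:system}) that were used,
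so Propositions~\ref{prop:open} and \ref{prop:global} hold.

{\em Conclusion.} The proof of Proposition~\ref{prop:adiabatic} applies
with unweighted norms and the new $F$, since the Coulomb term commutes
with $\op{S}_l$. In \S\ref{sec:proof} the bound on $\la\psi,U\psi\ra$
replaces $\|U\|_{L^\infty}$. In Lemma~\ref{lem:pencil} we use unique
continuation in $\R^3\setminus\{0\}$.

Finally, the resolvent bounds above show that $1_{B'}(\op{K}-i)^{-1}$
is compact for every ball $B'$, where $\op{K}$ is the Floquet
Hamiltonian of Appendix~\ref{app:scattering}. Outside $\op{E}$ this
operator $\op{K}$ has no eigenvalues, and the RAGE theorem
\cite[Theorem XI.115]{RS} gives the last assertion. \pfend

\section{Application to Modulated Planar Waveguides}
\label{sec:application}
\subsection{A criterion in one dimension.}
In one dimension the second alternative of Theorem~\ref{thm:dichotomy}
can often be excluded by inspection, even if the forcing is not a
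product.

\begin{cor}
\label{cor:oned}
Assume {\bf (H1)} and {\bf (H2)} with $d=m=1$. Suppose that the
essential infimum or the essential supremum of $W(\theta)/U$ over
$\{U>0\}$ depends on $\theta$. Then the conclusions of
Theorem~\ref{thm:main} hold.
\end{cor}
\pf Fix $\lambda<0$. The depths at which $\lambda$ is an eigenvalue of
$\op{H}_{a,g}(\theta)$ are the min-max values $a_j(g,\theta)$ of the
quotient
\[
\frac{\|u'\|^2-\lambda\|u\|^2+\la u,(V_{\rm s}+gW(\theta))u\ra}
{\la u,Uu\ra}.
\]
They are continuous in $(g,\theta)$ and tend to infinity with $j$. They
are distinct, because eigenvalues in one dimension are simple. In the
second alternative, connectedness would give $a_\star(g)=a_j(g,\theta)$
for one fixed $j$.

However, $a_j(g,\theta)/g$ tends to the essential infimum of
$W(\theta)/U$ as $g\to+\infty$. The lower bound is immediate. For the
upper bound, choose a $j$-dimensional subspace of $L^2(U\,dx)$
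supported where $W(\theta)/U$ is near its infimum, and approximate it
by a subspace of $H^1$. In the same way, the limit as $g\to-\infty$ is
the essential supremum. Both would thus be independent of $\theta$.
\pfend

\subsection{Lossless frequencies.}
In the dispersionless paraxial model of \cite[\S5]{MSW}, light in a
planar waveguide obeys
\begin{equation}
i\beta f_z+\tfrac12f_{xx}-\beta^2Q(x,z)f=0,
\end{equation}
where $\beta>0$ is proportional to the optical frequency. Take the
index profile $Q=-U(x)+sW(x,\nu z)$, with modulation depth $s$ and
wavenumber $\nu>0$. Setting $z=2\beta t$ gives (\ref{eq:schrod}) with
\[
(a,g,\omega)=(2\beta^2,\,2\beta^2s,\,2\beta\nu).
\]
This change of parameters is a diffeomorphism onto the region $a>0$.
Suppose that $W$ satisfies the hypotheses of Theorem~\ref{thm:main} or
of Corollary~\ref{cor:oned}. Then, by Fubini's theorem, {\em for almost
every modulation depth and period, the optical frequencies at which the
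waveguide has a lossless mode form a null set.}

Consider in particular the even two-soliton potentials of
\cite[\S2.5]{MSW}. Let $0<\rho_1<\rho_2$ and
$\rho_\pm=\rho_2\pm\rho_1$. In our normalization they are
\[
V=-\frac{32\rho_+^2\rho_-^2\,(P_1^2+P_2^2-2P_1P_2\cos\theta)}
{(\rho_-^2\cosh2\rho_+x+\rho_+^2\cosh2\rho_-x
-4\rho_1\rho_2\cos\theta)^2},
\]
with $P_1=\rho_1\cosh2\rho_2x$ and $P_2=\rho_2\cosh2\rho_1x$. Let $-U$
be the time average of $V$, and let $W=V+U$. The denominator is
comparable to $\cosh^22\rho_+x$, uniformly in $\theta$. Hence $U$ is
comparable to $e^{-4\rho_1|x|}$, and {\bf (H1)} and {\bf (H2)} hold.

Since $P_1-P_2$ changes sign, $V(\cdot,0)$ has a zero, and
$\sup W/U=1$ at $\theta=0$. At $\theta=\pi$ we have $V\le-cU$, so
$\sup W/U<1$. Corollary~\ref{cor:oned} therefore applies. The family
$-aU+gW$ has two breather modes at the separable point
$(a,g,\omega)=(1,1,4\rho_+\rho_-)$. At almost every other point, near
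or far, it has none of either parity, and all solutions scatter. The
zero-energy resonance that confined the rigorous results of \cite{MSW}
to odd solutions plays no role here.

\section{Conclusions}
For a large class of periodically forced wells, breather modes occur
only on a null set of the physical parameters. The only possible
exceptions are forcings that leave an energy level fixed at every
amplitude. This gives a precise form, at arbitrary strength, to the
expectation expressed in \cite{MSW,CLST}.

Several questions remain. The proof gives no rate of decay and does not
locate the exceptional parameters. It uses the freedom to vary the
depth, so it does not show that each fixed potential ionizes at almost
every frequency. It does not cover the dipole field, which is not
localized. Finally, a rigidly rotating forcing of a radial well
satisfies the second alternative of Theorem~\ref{thm:dichotomy}. We
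obtain ionization in that case only when one Fourier component is given
an amplitude of its own.

\appendix
\section{Estimates for Nonradiating Sources}
\label{app:sources}
We use Malgrange's method of dividing by a polynomial on complex
circles; see \cite[\S7.3]{Hormander}. Write $\zeta^2=\zeta\cdot\zeta$,
and let $T_\beta$ be the tube $|\im\zeta|<\beta$.

\begin{lemma}
\label{lem:holo}
If $f\in Y_\beta$ is nonradiating at $E>-\beta^2$, then
$\hat f(\zeta)/(\zeta^2-E)$ is holomorphic in $T_\beta$.
\end{lemma}
\pf For $d=1$ this restates the moment conditions. Let $d\ge2$, and let
$\Sigma=\{\zeta\in T_\beta:\zeta^2=E\}$.

If $E=k^2\ne0$, then $\hat f$ vanishes on the sphere
$\{k\sigma:|\sigma|=1\}$. This is a totally real submanifold of maximal
dimension in the complex manifold $\Sigma$. A point $\xi+iy\in\Sigma$
satisfies $\xi\cdot y=0$ and $|\xi|^2-|y|^2=E$. It can be joined to the
sphere within $\Sigma$ by shrinking $\xi$ and $y$. Hence $\hat f=0$ on
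$\Sigma$.

If $E=0$, the moment conditions say that each homogeneous Taylor term
of $\hat f$ has zero harmonic part, and so is divisible by $\zeta^2$.
Then $\hat f$ vanishes on the cone $\Sigma$ near the origin, and by
continuation along rays on all of $\Sigma$.

In either case the quotient is holomorphic wherever the gradient of
$\zeta^2$ is nonzero. The origin is removable by Hartogs' theorem.
\pfend

\noindent{\bf Proof of Proposition~\ref{prop:division}:} Let
$P(z)=p_0+p_1z+p_2z^2$, and let $h$ be holomorphic near the closed unit
disc. Factoring $P$ shows that $\sum|p_j|$ is at most four times the
geometric mean of $|P|$ on the unit circle. Since $\log|h|$ is
subharmonic,
\[
(|p_0|+|p_1|+|p_2|)^2|h(0)|^2\le16\int_\T|Ph|^2(e^{i\varphi})\,d\varphi.
\]
Let $\hat u=\hat f/(\zeta^2-E)$, and apply this on the line
$\zeta+rze_j$. For $|\im\zeta|+r<\beta$ we find
\begin{equation}
\big(|\zeta^2-E|+2r|\zeta_j|+r^2\big)^2|\hat u(\zeta)|^2
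\le16\int_\T|\hat f(\zeta+re^{i\varphi}e_j)|^2\,d\varphi.
\label{eq:malgrange}
\end{equation}
Fix $\gamma<\gamma'<\beta$. We sum over $j$, use
$|E|^{1/2}\le|\zeta|+|\zeta^2-E|+1$, and integrate over $\re\zeta$.
This bounds the $L^2$ norm of $(\la E\ra^{1/2}+|\zeta|)\hat u$ by
$C\|f\|_\beta$ on every plane $\im\zeta=y$ with $|y|\le\gamma'$. By the
Paley--Wiener theorem \cite[Theorem IX.13]{RS}, the restriction of
$\hat u$ to such a plane is the transform of $e^{y\cdot x}u$. Finitely
many of the weights $e^{y\cdot x}$ dominate $e^{\gamma|x|}$, and the
estimate in (a) follows. Uniqueness holds because $-\Delta$ has no
eigenvalues. Taking $j=1$ and $y=\tau e_1$ in (\ref{eq:malgrange}) also
gives
\begin{equation}
\tau r\|e^{\tau x_1}u\|\le2\|e^{\tau x_1+r|x_1|}f\|\qquad
(\tau,r>0,\ \tau+r<\beta).
\label{eq:carleman}
\end{equation}

For (b), suppose first that $\gamma>0$. Then
$\hat f=(\zeta^2-E)\hat u$ in a tube containing the sphere, so
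$\mu_S(E',f)=(E'-E)\mu_S(E',u)$ for $E'$ near $E$. If $\gamma=0$, then
$E>0$. The continuous function $\hat f$ must vanish on $|\xi|^2=E$ in
order that $\hat f/(|\xi|^2-E)$ be square integrable. \pfend

\noindent{\bf Proof of Proposition~\ref{prop:leftinverse}:} Let $E^0$
be the given point. For $\xi\in\R^d$ the polynomial
$z\mapsto(\xi+ze_1)^2-E^0$ has two roots. At least one of the radii
$\alpha/4$, $\alpha/2$, $3\alpha/4$ differs by at least $\alpha/8$ from
both of their moduli. Let $r(\xi)$ be the least such radius. For
$|z|=r(\xi)$ and $|E-E^0|<\alpha^2/128$ we have
$|(\xi+ze_1)^2-E|\ge c\la\xi\ra^2$. Define
\[
\widehat{\op{G}(E)f}(\xi)\doteq\int_\T
\frac{\hat f(\xi+r(\xi)e^{i\varphi}e_1)}
{(\xi+r(\xi)e^{i\varphi}e_1)^2-E}\,d\varphi.
\]
Plancherel's theorem, applied for each of the three radii, shows that
$\op{G}(E)$ is bounded from $Y_\alpha$ to $H^2$ and holomorphic in $E$.
If $f$ is nonradiating at $E$, the integral equals $\hat u(\xi)$ by
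Lemma~\ref{lem:holo} and the mean value property. \pfend

\noindent{\bf Proof of Proposition~\ref{prop:frozen}:} Fix
$\gamma\in(0,\alpha)$ with $E_{\min}>-\gamma^2$. By
Proposition~\ref{prop:division} with $\beta=\alpha$,
\[
\la E\ra^{1/2}\|u\|_\gamma+\|\nabla u\|_\gamma
\le C\big(\|(-\Delta+v-E)u\|_\alpha+\|u\|\big).
\]
If the proposition were false, a normalized sequence of counterexamples
would thus have bounded energies and be precompact in $L^2$. A limit
would be a nonzero $u\in Y_\gamma$ with $(-\Delta-E)u=-vu$, where
$v\in K$ and $E>-\gamma^2$. Since $vu\in Y_{\gamma+2\alpha}$,
Proposition~\ref{prop:division} gives $u\in Y_{\gamma+\alpha}$. By
iteration, $u$ belongs to every $Y_\beta$. Then (\ref{eq:carleman})
with $r=\alpha$ gives
$\tau\|e^{\tau x_1}u\|\le C\|e^{\tau x_1}u\|$ for all $\tau>0$, so
$u=0$. \pfend

\section{Scattering in the Absence of Breather Modes}
\label{app:scattering}
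The following result belongs to the theory of Howland \cite{Howland}
and Yajima \cite{Y77}. We include the proof under our hypotheses.

\begin{prop}
\label{prop:scatter}
Assume {\bf (H1)} and {\bf (H2)}. If $(a,g,\omega)\notin\op{E}$, then
(\ref{eq:scatter}) holds for every solution.
\end{prop}
\pf Let $T=2\pi/\omega$. On $T$-periodic functions with values in $L^2$
consider the self-adjoint operators $\op{K}_0=-i\partial_t-\Delta$ and
$\op{K}=\op{K}_0+V$. The Floquet Hamiltonian $\op{K}$ has no
eigenvalues, since its eigenvalue equation is (\ref{eq:cme}).

Put $\op{R}_0(z)=\bigoplus_n\op{R}(z+n\omega)$. For $\im z\ge0$ and
$z\notin\omega\mathbb{Z}$, the operator $V\op{R}_0(z)$ is compact on
$\ell^2(Y_\alpha)$ and norm continuous in $z$. Suppose that
$F+V\op{R}_0(z)F=0$. Then $\la F,\op{R}_0(z)F\ra$ is real. If
$\im z>0$, this forces $F=0$. If $z$ is real, it forces $F_n$ to be
nonradiating in every open channel. Then $\op{R}_0(z)F$ is square
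integrable by Proposition~\ref{prop:division}, and again $F=0$ because
$\op{K}$ has no eigenvalues. So $1+V\op{R}_0(z)$ is invertible.

It follows that $e^{-\alpha|x|}(\op{K}-z)^{-1}e^{-\alpha|x|}$ stays
bounded as $z$ approaches any compact interval in
$\R\setminus\omega\mathbb{Z}$. The same is true for $\op{K}_0$. Since
$e^{2\alpha|x|}V$ is bounded, the theory of locally smooth
perturbations \cite[Theorems XIII.30 and XIII.31]{RS} shows that
$e^{i\sigma\op{K}_0}e^{-i\sigma\op{K}}$ converges strongly as
$\sigma\to\pm\infty$ on the spectral subspace of $\op{K}$ for each such
interval. These subspaces span a dense set, so the convergence holds
everywhere.

Apply this to the restriction of a solution $f$ to $0\le t<T$, and let
$y(t)=e^{-it\Delta}f(t)$. We have
\[
\big(e^{i\sigma\op{K}_0}e^{-i\sigma\op{K}}f\big)(t)
=e^{it\Delta}y(t+\sigma).
\]
Hence $y(\cdot+\sigma)$ converges in $L^2([0,T];L^2)$. Since
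$\|y'(t)\|\le\|V\|_{L^\infty}\|f(0)\|$, the convergence is uniform on
$[0,T]$. Therefore $y(\sigma)$ has limits $f_\pm$ as
$\sigma\to\pm\infty$. \pfend

\end{document}
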